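\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\pr}{pr}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\title{Cohomology bounds for sheaves of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

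\begin{document}

\begin{abstract}
For all $p$ and $t$, we determine the largest value of $h^p(F(t))$ among semistable sheaves $F$ with a given Hilbert polynomial on complex projective schemes. The dimension and the multiplicity of $F$ are arbitrary, and a single stable sheaf attains all the maxima. We also classify the Hilbert polynomials of semistable sheaves and find the optimal bound on their regularity. Thus the theorems of Macaulay and Gotzmann extend from Hilbert schemes to Simpson's moduli spaces. In particular, we decide which moduli spaces of torsion sheaves on $\PP^N$ are nonempty. In an explicit range, we identify the moduli space with a relative Hilbert scheme.
\end{abstract}

\maketitle

\section{Introduction and the main results}
\subsection{Motivations and statement of the theorems}
Simpson's moduli space $\bM_X(P)$ of semistable sheaves with Hilbert polynomial $P$ on a projective scheme $X$ exists because these sheaves form a bounded family (\cite{simp}). Boundedness leaves three basic questions open. For which $P$ do semistable sheaves exist? How large can their cohomology groups be? How large can their Castelnuovo--Mumford regularity be?

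For ideal sheaves, the answers are given by lexicographic ideals, through the work of Macaulay, Gotzmann and Sbarra (\cite{mac,gotz,sbarra}). For sheaves of dimension one, J. Choi and K. Chung obtained the sharp cohomology bounds by studying the spectrum of a sheaf (\cite{cc}). Their result extends Hartshorne's form of Max Noether's theorem (\cite{har86}). In general one has the boundedness theorems of Maruyama, Simpson and Langer (\cite{maru,simp,langer}) and the Le Potier--Simpson estimate (\cite[\S3.3]{HL}), but these do not give the optimal values. In this paper we answer the three questions for every dimension and every multiplicity.

We work over $\CC$ and fix an embedding $X\subset\PP^N$. For $q\ge 0$ and $t\in\ZZ$, put
\[ B_q(t)=\chi(\cO_{\PP^q}(t))=\binom{t+q}{q},\qquad b_q(t)=\begin{cases}B_q(t)&\text{if } t\ge0,\\ 0&\text{if } t<0.\end{cases}\]
Let $F$ be a pure sheaf of dimension $n\ge1$ on $X$. Its multiplicity $d$ and its slope $\mu(F)$ are defined by
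\[\chi(F(t))=dB_n(t)+d\mu(F)B_{n-1}(t)+(\text{terms of degree}\le n-2).\]
We call $F$ \emph{$\mu$-semistable} if $\mu(F')\le\mu(F)$ for every nonzero subsheaf $F'\subset F$. Every sheaf which is semistable in the sense of Simpson is $\mu$-semistable.

An integer-valued polynomial $P$ with leading term $dt^n/n!$, where $d,n\ge1$, can be written in exactly one way as
\begin{equation}\label{eq:type}
P(t-k)=\sum_{i=1}^{d-1}B_n(t-i)+\sum_{i=1}^{n-1}B_{n+1-i}(t-e_i-1)+B_1(t-e_n)
\end{equation}
with integers $k,e_1,\dots,e_n$ such that $0\le e_1<d$ (Lemma \ref{lem:type}). We call $(d,k;e_1,\dots,e_n)$ the \emph{type} of $P$, and also the type of any sheaf with Hilbert polynomial $P$. Define
\begin{align*}
\lambda^0_n(t)&=\sum_{i=1}^{d-1}b_n(t-i)+\sum_{i=1}^{n-1}b_{n+1-i}(t-e_i-1)+b_1(t-e_n),\\
\lambda^p_n(t)&=b_p(e_{n-p+1}-t-p-1)-b_p(e_{n-p}-t-p-1)\qquad(0<p<n),\\
\lambda^n_n(t)&=\sum_{i=1}^{d-1}b_n(i-t-n-1)+b_n(e_1-t-n-1).
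\end{align*}

\begin{theo}\label{thm:main}
Let $F$ be a $\mu$-semistable sheaf of type $(d,k;e_1,\dots,e_n)$ on a projective scheme $X$.
\begin{enumerate}
\item We have $e_1\le e_2\le\cdots\le e_n$.
\item For all $0\le p\le n$ and all $t\in\ZZ$,
\begin{equation}\label{eq:bound} h^p(F(t-k))\le\lambda^p_n(t).\end{equation}
\end{enumerate}
Conversely, if the type of a polynomial $P$ satisfies \textup{(1)}, then there is a stable sheaf $L_P$ on $\PP^{n+1}$ with Hilbert polynomial $P$ which gives equality in \eqref{eq:bound} for all $p$ and $t$ simultaneously.
\end{theo}

\begin{rema}
For $n=1$ this is the theorem of Choi and Chung \cite{cc}. For $d=1$, part (1) is Macaulay's condition on Hilbert polynomials, and part (2) is a version of Sbarra's theorem \cite{sbarra} in which only the Hilbert polynomial is fixed. For two-dimensional sheaves on $\PP^3$, part (1) is the bound on $\mathrm{ch}_3$ which B. Schmidt obtained from tilt stability (\cite[\S4]{schmidt}). For sheaves of rank two on $\PP^3$ it gives Hartshorne's bounds on $c_3$ (Example \ref{ex:c3}).

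Bertone and Roggero bound the sections and the second Chern class of a torsion-free sheaf on $\PP^n$ by means of its splitting type, and give polynomial bounds for the cohomology of reflexive sheaves (\cite{br}). There are also bounds of Gotzmann type for arbitrary modules and sheaves (\cite{dellaca,nagel}). These use information beyond the Hilbert polynomial, such as the degrees of generators.
\end{rema}

We outline the proof. As in \cite{simp,cc}, a finite linear projection turns $F$ into a torsion-free sheaf $G$ on $\PP^n$ with twisted Higgs fields $G\to G(1)$. The splitting type of $G$ on a general line has no gaps (Proposition \ref{prop:spectrum}), and this gives the bounds on the line. We then pass from the line to $\PP^n$ along a general flag, by the method of Mumford (\cite[Lecture 14]{mum}, see also \cite{green}).

The difficulty is that semistability is lost on restriction to a linear subspace. Moreover, the splitting type alone does not give the sharp bounds: it controls the multiplication of sections only from degree $d-1$ on, whereas we need to control it from degree $e_1$ on. We therefore isolate a consequence of semistability which involves just two lines through a point, and so survives on a general plane. Together with an equality statement on the line (Lemma \ref{lem:line}), it gives the persistence property on which the induction rests (Proposition \ref{prop:ind}). The sheaf $L_P$ comes from a lexicographic ideal, taken modulo an irreducible form of degree $d$ (Example \ref{ex:lex}).

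The first consequence is Macaulay's theorem for semistable sheaves.

\begin{theo}\label{thm:mac}
For a polynomial $P$ of type $(d,k;e_1,\dots,e_n)$, the following are equivalent.
\begin{enumerate}
\item $P$ is the Hilbert polynomial of a $\mu$-semistable sheaf on some projective scheme.
\item $P$ is the Hilbert polynomial of a torsion-free sheaf of rank one on an integral hypersurface of degree $d$ in $\PP^{n+1}$.
\item $e_1\le e_2\le\cdots\le e_n$.
\end{enumerate}
In particular, for every $N>n$ the space $\bM_{\PP^N}(P)$ is nonempty if and only if $e_1\le\cdots\le e_n$.
\end{theo}

The hypothesis $N>n$ is essential. For torsion-free sheaves on $\PP^2$, existence is governed by the fractal curve of Dr\'ezet and Le Potier (\cite{dlp}). The second consequence is Gotzmann's theorem for semistable sheaves.

\begin{theo}\label{thm:gotz}
Let $F$ be a $\mu$-semistable sheaf of type $(d,k;e_1,\dots,e_n)$.
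\begin{enumerate}
\item $F$ is $(\max\{d-1,e_n\}-k)$-regular.
\item If $n\ge2$, the module $\bigoplus_tH^0(F(t))$ is generated in degrees $\le e_n-k$, and $h^0(F(t-k))=\lambda^0_n(t)$ for all $t\ge e_n-1$.
\end{enumerate}
The bounds on the regularity and on the degrees of generators are attained for every Hilbert polynomial that occurs.
\end{theo}

In \S\ref{sec:hilb} we use the bounds to classify sheaves. If $n\ge2$, $e_n\le d-3$ and $2e_1<d$, then every $\mu$-semistable sheaf is a twisted ideal sheaf on a hypersurface, and $\bM_{\PP^{n+1}}(P)$ is a projective bundle over a Hilbert scheme (Theorem \ref{thm:hilb}). Our bounds are sharp on every $X$ which contains a linear $\PP^{n+1}$, but they need not be sharp on other schemes (Corollary \ref{cor:linear}). Characteristic zero is used in Proposition \ref{prop:spectrum}, and we leave open whether Theorem \ref{thm:main} holds in positive characteristic.

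\section{The spectrum of a sheaf of dimension $n$}\label{sec:spectrum}
We begin with the expansion \eqref{eq:type}. Write $\Delta P(t)=P(t)-P(t-1)$.

\begin{lem}\label{lem:type}
The type of $P$ exists and is unique. If $P$ has type $(d,k;e_1,\dots,e_n)$ and $n\ge2$, then $\Delta P$ has type $(d,k;e_1,\dots,e_{n-1})$.
\end{lem}
\begin{proof}
For $P(t)=dt+\chi$, the identity \eqref{eq:type} says that $\chi+\frac{d(d-3)}2=kd-e_1$. This determines $k$ and $e_1$. Let $n\ge2$. We have $\Delta B_q=B_{q-1}$ and $B_1(t-e_{n-1}-1)+1=B_1(t-e_{n-1})$. Hence $\Delta$ transforms the right side of \eqref{eq:type} into the same expression with $n-1$ in place of $n$. By induction, there are unique $k,e_1,\dots,e_{n-1}$ for which \eqref{eq:type} holds up to an integer constant. Raising $e_n$ by one lowers the right side by one, so exactly one value of $e_n$ removes this constant.
\end{proof}

Let $F$ be a pure sheaf of dimension $n$ and multiplicity $d$, regarded as a sheaf on $\PP^N$. Projection from a linear subspace of codimension $n+1$ disjoint from the support of $F$ gives a finite morphism $\pi$ from the scheme-theoretic support to $\PP^n$. Put
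\[G=\pi_*F,\qquad W=H^0(\PP^N,\cO(1)).\]
Then $H^p(F(t))=H^p(G(t))$ for all $p$ and $t$. Each $w\in W$ acts as a homomorphism $G\to G(1)$, and the linear forms on $\PP^n$ form a subspace of $W$ which acts in the usual way. The action restricts to every linear subspace of $\PP^n$.

A subsheaf $G'$ of $G$, or of a restriction of $G$, is \emph{invariant} if $w(G')\subset G'(1)$ for all $w\in W$. The invariant subsheaves of $G$ are the direct images of the subsheaves of $F$. The torsion subsheaf of $G$ is invariant and $F$ is pure, so $G$ is torsion-free. It has rank $d$, and $\mu(F)=c_1(G)/d$. Thus $F$ is $\mu$-semistable if and only if no invariant subsheaf of $G$ has larger slope than $G$.

\begin{defi}
The sheaf $G$ is locally free along a general line $\ell\subset\PP^n$. Write
\[G|_\ell\cong\bigoplus_{i=1}^d\cO_\ell(a_i),\qquad a_1\ge\cdots\ge a_d.\]
We call $[a_1,\dots,a_d]$ the \emph{spectrum} of $F$ with respect to $\pi$. It is \emph{balanced} if $a_i-a_{i+1}\le1$ for all $i$. For $a\in\ZZ$, let $A_a(\ell)\subset G|_\ell$ be the sum of the summands of degree at least $a$.
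\end{defi}

The subbundle $A_a(\ell)$ does not depend on the splitting, since $A_a(\ell)(-a)$ is the subsheaf of $G|_\ell(-a)$ generated by global sections. For $n=1$ we recover the spectrum of \cite{cc}. The proof of the next proposition is the descent argument from the Grauert--M\"ulich theorem (\cite[II, \S2.1]{oss}), applied in the presence of the Higgs fields.

\begin{prop}\label{prop:spectrum}
Let $F$ be $\mu$-semistable with spectrum $[a_1,\dots,a_d]$.
\begin{enumerate}
\item For each integer $a$ with $a_d<a\le a_1$, at least one of the following holds.
\begin{enumerate}
\item[(i)] For a general line $\ell$, the subbundle $A_a(\ell)$ is not invariant.
\item[(ii)] We have $n\ge2$, and for two general lines $\ell,\ell'$ through a general point $x$, the subspaces $A_a(\ell)|_x$ and $A_a(\ell')|_x$ of the fiber $G|_x$ are different.
\end{enumerate}
\item The spectrum is balanced.
\end{enumerate}
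\end{prop}
\begin{proof}
(1) Note that $A_a(\ell)$ has larger slope than $G|_\ell$. For $n=1$, this and semistability give (i).

Let $n\ge2$. Let $U$ be the dense open set of lines along which $G$ is locally free with splitting type $[a_1,\dots,a_d]$. Put $\Phi=\{(x,\ell): x\in\ell,\ \ell\in U\}$, with projection $\pr\colon\Phi\to\PP^n$. By cohomology and base change, the bundles $A_a(\ell)$ fit together to a subbundle $\cA\subset\pr^*G$. We say that $\cA$ \emph{descends} if its fiber at $(x,\ell)$, as a subspace of $G|_x$, depends only on $x$. The variety $\Phi\times_{\PP^n}\Phi$ of triples $(x,\ell,\ell')$ is irreducible, and equality of the two subspaces is a closed condition on it. Hence (ii) holds unless $\cA$ descends.

Suppose that $\cA$ descends. Pulling $\cA$ back by a rational section of $\pr$ gives a subbundle of $G$ over a dense open set. Let $G'\subset G$ be the saturated subsheaf which extends it. Since $G'$ is a subbundle outside codimension two, we have $G'|_\ell=A_a(\ell)$ for general $\ell$. So $G'$ has larger slope than $G$ and cannot be invariant. Thus some $w\in W$ induces a nonzero map $G'\to(G/G')(1)$. The target is torsion-free, so this map is nonzero at a general point, and hence on a general line. This is (i).

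(2) Suppose that $a_i-a_{i+1}\ge2$, and put $a=a_i$. All summands of the bundle $\mathcal{H}om(A_a(\ell),G|_\ell/A_a(\ell))$ have degree at most $-2$. Hence $A_a(\ell)$ is invariant and (i) fails. This is a contradiction if $n=1$. For $n\ge2$, the derivative of the subspace $\cA$ along the fibers of $\pr$ is a homomorphism
\[T_{\Phi/\PP^n}\longrightarrow\mathcal{H}om(\cA,\pr^*G/\cA).\]
The restriction of $T_{\Phi/\PP^n}$ to each line $\ell\subset\Phi$ is $\cO_\ell(-1)^{\oplus(n-1)}$, so this homomorphism vanishes. The nonempty fibers of $\pr$ are open subsets of $\PP^{n-1}$ and the characteristic is zero. Therefore $\cA$ descends. We have seen that this implies (i), a contradiction.
\end{proof}

Fix $0\le e_1<d$, and consider the bundle
\[E_0=\cO_{\PP^1}(-e_1)\oplus\bigoplus_{i=1}^{d-1}\cO_{\PP^1}(-i).\]
It has type $(d,0;e_1)$, and $h^p(E_0(t))=\lambda^p_1(t)$ for $p=0,1$. Its splitting type is the \emph{deepest spectrum} of \cite{cc}. Part (1) of the following lemma is their bound, and part (2) is what we need to know about equality.

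\begin{lem}\label{lem:line}
Let $E=\bigoplus_{i=1}^d\cO_{\PP^1}(a_i)$ have type $(d,0;e_1)$, where $[a_1,\dots,a_d]$ is balanced.
\begin{enumerate}
\item We have $h^p(E(t))\le\lambda^p_1(t)$ for $p=0,1$ and all $t$.
\item Suppose that $h^0(E(t))=\lambda^0_1(t)$ for some $t\ge e_1$. Then $a_1\ge-t$, at most one $a_i$ equals $-t-1$, and $h^0(E(t+1))=\lambda^0_1(t+1)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $u(s)=\#\{i: a_i\ge-s\}$, so that $h^0(E(t))=\sum_{s\le t}u(s)$. Since the spectrum is balanced,
\begin{equation}\label{eq:growth}
u(s+1)\ge\min\{u(s)+1,d\}\quad\text{whenever } u(s)\ge1.
\end{equation}
The corresponding function for $E_0$ is
\[u_0(s)=\begin{cases}0&\text{if } s<0,\\ s&\text{if } 0\le s<e_1,\\ \min\{s+1,d\}&\text{if } s\ge e_1.\end{cases}\]

(1) Suppose that $u(s)>u_0(s)$. Then $u_0(s)<d$, so $u_0(s)\ge s$ and $u(s)\ge\max\{s+1,1\}$. By \eqref{eq:growth}, we get $u(s')\ge u_0(s')$ for all $s'\ge s$. Thus no negative term of the sequence $u-u_0$ comes after a positive term. The sum of this sequence is zero, because $E$ and $E_0$ have the same Hilbert polynomial. Hence its partial sums are nonpositive. This proves the case $p=0$, and the case $p=1$ follows since the Euler characteristics agree.

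(2) Applying (1) at $t-1$ gives $u(t)\ge u_0(t)=\min\{t+1,d\}\ge1$. So $a_1\ge-t$, and \eqref{eq:growth} gives $u(t+1)\ge u_0(t+1)$. Applying (1) at $t+1$ gives the opposite inequality. Hence $h^0(E(t+1))=\lambda^0_1(t+1)$, and $u(t+1)-u(t)\le u_0(t+1)-u_0(t)\le1$.
\end{proof}

\section{The proof of the main theorem}\label{sec:proof}
Let $F$ be $\mu$-semistable of type $(d,k;e_1,\dots,e_n)$. After replacing $F$ by $F(-k)$, we may assume that $k=0$. For $n=1$, the bounds follow from Proposition \ref{prop:spectrum} and Lemma \ref{lem:line}. So let $n\ge2$.

Choose a general flag
\[x\in\ell=\PP^1\subset\PP^2\subset\cdots\subset\PP^n\]
and a general line $\ell'\subset\PP^2$ through $x$. Put $G_m=G|_{\PP^m}$. Each $G_m$ is torsion-free (\cite[Corollary 1.1.14]{HL}), so for $2\le m\le n$ there are exact sequences
\begin{equation}\label{eq:restr}
0\longrightarrow G_m(-1)\longrightarrow G_m\longrightarrow G_{m-1}\longrightarrow0,
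\end{equation}
compatible with the action of $W$. By Lemma \ref{lem:type}, the sheaf $G_m$ has type $(d,0;e_1,\dots,e_m)$. Any two distinct lines through a point span a plane, so the triple $(x,\ell,\ell')$ is general. Proposition \ref{prop:spectrum} therefore gives the following property.
\begin{enumerate}
\item[$(*)$] If $a_d<a\le a_1$ and $A_a(\ell)|_x=A_a(\ell')|_x$, then $A_a(\ell)$ is not invariant.
\end{enumerate}

Let $\lambda^p_m$ be the functions of \S1 formed with $(d;e_1,\dots,e_m)$. For $m\ge2$, put
\[\gamma_m(t)=b_1(t-e_{m-1})-b_1(t-e_m).\]
The identities $\sum_{s\le t}b_{q-1}(s)=b_q(t)$ and $b_1(t)-b_1(-t-2)=t+1$ give
\begin{align}
\sum_{s\le t}\lambda^0_{m-1}(s)&=\lambda^0_m(t)+\gamma_m(t),\label{eq:rec0}\\
e_m-e_{m-1}&=\lambda^1_m(t)+\gamma_m(t),\label{eq:rec1}\\
\sum_{s>t}\lambda^{p-1}_{m-1}(s)&=\lambda^p_m(t)\qquad(2\le p\le m).\label{eq:recp}
\end{align}
These hold for arbitrary integers $e_i$. If $e_{m-1}\le e_m$, then $\gamma_m(t)$ is the number of integers $s\le t$ with $e_{m-1}\le s<e_m$.

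\begin{prop}\label{prop:ind}
The following statements hold for $2\le m\le n$.
\begin{enumerate}
\item[(a)] $e_{m-1}\le e_m$.
\item[(b)] $h^p(G_m(t))\le\lambda^p_m(t)$ for all $0\le p\le m$ and all $t$.
\item[(c)] $h^0(G_m(t))=\lambda^0_m(t)$ for $t\ge e_m-1$.
\item[(d)] $W\cdot H^0(G_m(t))=H^0(G_m(t+1))$ for $t\ge e_m$.
\item[(e)] $h^0(G_{m-1}(t))=\lambda^0_{m-1}(t)$ for $t\ge e_m$.
\end{enumerate}
\end{prop}
\begin{proof}
We use induction on $m$. Statement (b) also holds for $m=1$, by Lemma \ref{lem:line}. Let
\[r_t\colon H^0(G_m(t))\longrightarrow H^0(G_{m-1}(t))\]
be the restriction map, and put $\delta(t)=\lambda^0_{m-1}(t)-\operatorname{rank}r_t$. By (b) for $m-1$, we have $\delta(t)\ge0$. Equality holds if and only if $r_t$ is surjective and $h^0(G_{m-1}(t))=\lambda^0_{m-1}(t)$.

By \eqref{eq:restr}, the rank of $r_t$ is $h^0(G_m(t))-h^0(G_m(t-1))$. Also $h^0(G_m(t))=0$ for $t\ll0$. Hence \eqref{eq:rec0} gives
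\begin{equation}\label{eq:partial}
\sum_{s\le t}\delta(s)=\lambda^0_m(t)-h^0(G_m(t))+\gamma_m(t).
\end{equation}
For $t\gg0$, both $\lambda^0_m(t)$ and $h^0(G_m(t))$ equal $\chi(G_m(t))$. Therefore
\begin{equation}\label{eq:total}
\sum_{s\in\ZZ}\delta(s)=e_m-e_{m-1}.
\end{equation}
This proves (a).

\smallskip
\noindent\emph{Claim.} If $t\ge e_{m-1}$ and $\delta(t)=0$, then
\[W\cdot H^0(G_{m-1}(t))=H^0(G_{m-1}(t+1)),\]
and this space has dimension $\lambda^0_{m-1}(t+1)$.
\smallskip

For $m\ge3$, the claim follows from (c) and (d) for $m-1$. Let $m=2$. The statement on the dimension follows from part (2) of Lemma \ref{lem:line}. Put $A=A_{-t}(\ell)$. Then $H^0(G_1(t))=H^0(A(t))$, and the products of these sections with the linear forms on $\ell$ span $H^0(A(t+1))$. The codimension of $H^0(A(t+1))$ in $H^0(G_1(t+1))$ is the number of $a_i$ equal to $-t-1$. By Lemma \ref{lem:line}, this number is at most one. We may assume that it is one, and then $a_d<-t\le a_1$.

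Consider the image $V$ of the evaluation map $H^0(G_2(t))\to G(t)|_x$. Since $r_t$ is surjective, $V=A(t)|_x$. On the other hand, every section of $G_2(t)$ restricts on $\ell'$ to a section of $A_{-t}(\ell')(t)$. It follows that $A_{-t}(\ell)|_x\subset A_{-t}(\ell')|_x$. The two spaces have the same dimension, so they are equal. By $(*)$, there is $w\in W$ with $w(A)\not\subset A(1)$. Since $A(t)$ is globally generated, $w\cdot H^0(A(t))$ is not contained in $H^0(A(t+1))$. This supplies the missing dimension and proves the claim.

In the situation of the claim, $r_{t+1}$ maps $W\cdot H^0(G_m(t))$ onto $H^0(G_{m-1}(t+1))$. We obtain the \emph{persistence property}
\begin{equation}\label{eq:persist}
t\ge e_{m-1}\ \text{ and }\ \delta(t)=0\quad\Longrightarrow\quad\delta(t+1)=0.
\end{equation}
We deduce that
\begin{equation}\label{eq:gamma}
\gamma_m(t)\le\sum_{s\le t}\delta(s)\le e_m-e_{m-1}\qquad\text{for all } t.
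\end{equation}
The second inequality follows from \eqref{eq:total}. The first is clear if $\delta(s)\ge1$ for all $s$ with $e_{m-1}\le s\le t$. Otherwise \eqref{eq:persist} shows that $\delta(s)=0$ for all $s>t$. In that case the sum equals $e_m-e_{m-1}$, which is at least $\gamma_m(t)$.

Now \eqref{eq:partial} and \eqref{eq:gamma} give (b) for $p=0$. For $t\ge e_m-1$ we have $\gamma_m(t)=e_m-e_{m-1}$, so both inequalities in \eqref{eq:gamma} are equalities. This proves (c). It also shows that $\delta(t)=0$ for $t\ge e_m$, which gives (e). For such $t$, the claim shows that $W\cdot H^0(G_m(t))$ maps onto $H^0(G_{m-1}(t+1))$. This subspace also contains the kernel of $r_{t+1}$, which is the product of $H^0(G_m(t))$ with a linear form. This proves (d).

It remains to prove (b) for $p\ge1$. The cohomology sequence of \eqref{eq:restr} gives
\[h^1(G_m(s-1))-h^1(G_m(s))\le\dim\operatorname{coker}r_s\le\delta(s).\]
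Sum over $s>t$. By Serre vanishing, \eqref{eq:total}, \eqref{eq:gamma} and \eqref{eq:rec1}, we get
\[h^1(G_m(t))\le\sum_{s>t}\delta(s)\le e_m-e_{m-1}-\gamma_m(t)=\lambda^1_m(t).\]
For $p\ge2$, the same sequence and the induction hypothesis give
\[h^p(G_m(s-1))-h^p(G_m(s))\le h^{p-1}(G_{m-1}(s))\le\lambda^{p-1}_{m-1}(s).\]
Summing over $s>t$ and using \eqref{eq:recp}, we obtain $h^p(G_m(t))\le\lambda^p_m(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $H^p(F(t))=H^p(G_n(t))$, parts (1) and (2) are statements (a) and (b) of Proposition \ref{prop:ind}. The sheaf $L_P$ is constructed in the next example.
\end{proof}

\begin{exam}\label{ex:lex}
Let $P$ have type $(d,k;e_1,\dots,e_n)$ with $e_1\le\cdots\le e_n$. Put $e_0=0$ and $c_i=e_i-e_{i-1}$. Let $S=\CC[x_0,\dots,x_{n+1}]$, with irrelevant ideal $\fm$. For $0\le i\le n$, consider the monomial $v_i=x_1^{c_1}\cdots x_i^{c_i}$ of degree $e_i$, where $v_0=1$, and the ideal
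\[I_i=(v_0x_0,\ v_1x_1,\ \dots,\ v_{i-1}x_{i-1},\ v_i).\]
A monomial $\prod x_j^{\alpha_j}$ lies in $I_i$ if and only if $(\alpha_0,\dots,\alpha_i)\ge(0,c_1,\dots,c_i)$ in the lexicographic order. Hence $S=I_0\supset I_1\supset\cdots\supset I_n$, and
\begin{equation}\label{eq:stanley}
I_i=\bigoplus_{j=0}^{i-1}v_jx_j\,\CC[x_j,\dots,x_{n+1}]\ \oplus\ v_i\,\CC[x_i,\dots,x_{n+1}]
\end{equation}
as a graded vector space. For $1\le i\le n$, the quotient
\[T_i=I_{i-1}/I_i\cong\bigl(S/(x_0,\dots,x_{i-1},x_i^{c_i})\bigr)(-e_{i-1})\]
is free over $\CC[x_{i+1},\dots,x_{n+1}]$, with one generator in each degree $s$ such that $e_{i-1}\le s<e_i$. In particular, $H^q_\fm(T_i)=0$ for $q\ne n+1-i$.

The form
\[f=x_0x_2^{d-1}+x_1^d\]
is irreducible. Since $c_1<d$, it lies in $(x_0,v_1x_1)\subset I_n$. Put $\Lambda_i=I_i/(f)$, let $L$ be the sheaf associated with $\Lambda_n$, and set $L_P=L(k)$. This is a torsion-free sheaf of rank one on the integral hypersurface $\{f=0\}$, so it is stable. We show that $h^p(L(t))=\lambda^p_n(t)$ for all $p$ and $t$.

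Note that $b_{n+1}(t-1)-b_{n+1}(t-d)=\sum_{i=1}^{d-1}b_n(t-i)$. So \eqref{eq:stanley} gives
\[\dim(\Lambda_n)_t=\lambda^0_n(t),\qquad\dim(\Lambda_1)_t=\sum_{i=1}^{d-1}b_n(t-i)+b_n(t-e_1).\]
In particular, $L_P$ has Hilbert polynomial $P$. Consider the exact sequences
\[0\longrightarrow\Lambda_i\longrightarrow\Lambda_{i-1}\longrightarrow T_i\longrightarrow0.\]
The ring $\Lambda_0=S/(f)$ is Cohen--Macaulay of dimension $n+1$. By the sequence for $i=1$, so is the module $\Lambda_1$. For $2\le i\le n$, induction on $i$ gives
\[H^q_\fm(\Lambda_i)\cong\begin{cases}0&\text{if } q\le n+1-i,\\ H^{n+1-i}_\fm(T_i)&\text{if } q=n+2-i,\\ H^q_\fm(\Lambda_{i-1})&\text{if } q\ge n+3-i.\end{cases}\]
Thus $\Lambda_n$ has depth at least two, and $h^0(L(t))=\dim(\Lambda_n)_t=\lambda^0_n(t)$. For $0<p<n$, we get
\[h^p(L(t))=\dim H^p_\fm(T_{n+1-p})_t=\sum_{s=e_{n-p}}^{e_{n-p+1}-1}b_{p-1}(s-t-p)=\lambda^p_n(t).\]
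Finally, $H^n(L(t))=H^{n+1}_\fm(\Lambda_1)_t$. The module $\Lambda_1$ is free over a linear Noether normalization of $S/(f)$. Its Hilbert function shows that the free generators have degrees $1,\dots,d-1$ and $e_1$. Hence $h^n(L(t))=\lambda^n_n(t)$.
\end{exam}

\section{Hilbert polynomials and regularity of semistable sheaves}
We now deduce the analogues of the theorems of Macaulay and Gotzmann.

\begin{proof}[Proof of Theorem \ref{thm:mac}]
Theorem \ref{thm:main} shows that (1) implies (3), and Example \ref{ex:lex} shows that (3) implies (2). A torsion-free sheaf of rank one on an integral scheme is stable, so (2) implies (1). For $N>n$, a linear embedding $\PP^{n+1}\subset\PP^N$ makes $L_P$ a point of $\bM_{\PP^N}(P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gotz}]
We may assume that $k=0$. Put $r=\max\{d-1,e_n\}$. Since $e_i\le e_n$ for all $i$, we have $\lambda^p_n(r-p)=0$ for $1\le p\le n$. So part (1) follows from Theorem \ref{thm:main}. Part (2) consists of statements (c) and (d) of Proposition \ref{prop:ind} for $m=n$.

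We show that the sheaf $L$ of Example \ref{ex:lex} attains both bounds. The ideal $J=(v_0x_0,\dots,v_nx_n)$ contains $f$. Hence $\Lambda_n=\bigoplus_tH^0(L(t))$ surjects onto $I_n/J\cong\CC[x_{n+1}](-e_n)$. So $\Lambda_n$ is not generated in degrees less than $e_n$, and $L(e_n-1)$ is not globally generated. In particular, $L$ is not $(e_n-1)$-regular. If $d-1>e_n$, then $h^n(L(d-2-n))=\lambda^n_n(d-2-n)>0$, so $L$ is not $(d-2)$-regular.
\end{proof}

\begin{exam}\label{ex:c3}
Let $F$ be a $\mu$-semistable torsion-free sheaf of rank two on $\PP^3$, with Chern classes $c_1,c_2,c_3$. The Riemann--Roch formula gives the following table.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|}
\hline
$c_1$ & $(d,k;e_1,e_2)$ & $2(e_3-e_2)$\\
\hline
$-1$ & $(2,0;0,c_2)$ & $c_2^2-c_3$\\
$0$ & $(2,1;1,c_2+1)$ & $c_2^2+c_2-c_3$\\
\hline
\end{tabular}
\end{center}
So $e_2\le e_3$ says that $c_3\le c_2^2$ in the first case and $c_3\le c_2^2+c_2$ in the second. These are Hartshorne's bounds for semistable reflexive sheaves (\cite[Theorem 8.2]{har80}).
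\end{exam}

\section{Description of $\bM_X(P)$ via relative Hilbert schemes}\label{sec:hilb}
Choi and Chung describe the deepest stratum of the moduli space of plane sheaves inside a relative Hilbert scheme (\cite[\S4]{cc}). For $n\ge2$, statement (e) of Proposition \ref{prop:ind} restricts the spectrum of every sheaf with a given Hilbert polynomial. When $e_n$ is small compared with $d$, this leads to a description of the whole moduli space. For two-dimensional sheaves of sufficiently large degree on threefolds, descriptions of this kind are due to Gholampour, Sheshmani and Thomas \cite{gst} and to Feyzbakhsh and Thomas \cite{ft}.

Let $P$ have type $(d,k;e_1,\dots,e_n)$ with $e_1\le\cdots\le e_n$, and put
\[Q(t)=B_{n+1}(t)-B_{n+1}(t-d)-P(t-k).\]
This is the Hilbert polynomial of the ring $S/I_n$ in Example \ref{ex:lex}. It has degree less than $n$ and depends only on $e_1,\dots,e_n$.

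\begin{defi}
Let $\bB(d,Q)$ be the relative Hilbert scheme of pairs $Z\subset Y$, where $Y\subset\PP^{n+1}$ is a hypersurface of degree $d$ and $Z$ is a closed subscheme with Hilbert polynomial $Q$.
\end{defi}

\begin{theo}\label{thm:hilb}
Suppose that $n\ge2$, $e_n\le d-3$ and $2e_1<d$.
\begin{enumerate}
\item The $\mu$-semistable sheaves on $X\subset\PP^N$ with Hilbert polynomial $P$ are exactly the twisted ideal sheaves $I_{Z,Y}(k)$, where $Y\subset X$ is a hypersurface of degree $d$ in a linear subspace $\PP^{n+1}\subset\PP^N$, and $Z\subset Y$ has Hilbert polynomial $Q$. All of them are stable.
\item The moduli space $\bM_{\PP^{n+1}}(P)$ is isomorphic to $\bB(d,Q)$, which is a projective bundle over $\Hilb^Q(\PP^{n+1})$.
\end{enumerate}
\end{theo}
\begin{proof}
We may assume that $k=0$ and, after enlarging $\PP^N$, that $N>n$. A sheaf with Hilbert polynomial $P$ has slope $\mu=-\frac{d-1}2-\frac{e_1}d$. If $Y'\subset\PP^{n+1}$ is a hypersurface of degree $d'$ with $1\le d'<d$, the hypothesis $2e_1<d$ gives
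\begin{equation}\label{eq:slope}
\mu(\cO_{Y'}(d'-d))=-\frac{d-1}2-\frac{d-d'}2<\mu.
\end{equation}

(1) Take a nonzero subsheaf of $I_{Z,Y}$ with multiplicity $d'<d$. Its saturation in $\cO_Y$ is the ideal of a hypersurface of degree $d-d'$ contained in $Y$. This ideal is isomorphic to $\cO_{Y'}(d'-d)$, where $Y'$ is the residual hypersurface. So $I_{Z,Y}$ is stable by \eqref{eq:slope}.

Conversely, let $F$ be $\mu$-semistable with Hilbert polynomial $P$. We first show that
\begin{equation}\label{eq:top}
h^n(F(d-n-2))=1,\qquad h^n(F(d-n-3))\le n+2.
\end{equation}
Since $e_1\le d-3$, we have $\lambda^n_n(d-n-2)=1$ and $\lambda^n_n(d-n-3)=n+2$. Suppose that $H^n(F(d-n-2))=0$. As $\lambda^p_n(d-2-p)=0$ for $0<p<n$, the sheaf $F$ is then $(d-2)$-regular. So is the bundle $G_1$ of \S\ref{sec:proof}, which means that $h^1(G_1(d-3))=0$. But $d-3\ge e_2$, so Proposition \ref{prop:ind}(e) gives $h^0(G_1(d-3))=\lambda^0_1(d-3)$. Hence $h^1(G_1(d-3))=\lambda^1_1(d-3)=1$. This contradiction proves \eqref{eq:top}.

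Let $F^D=\mathcal{E}xt^{N-n}(F,\omega_{\PP^N})$. It is a pure $\cO_X$-module of dimension $n$ and multiplicity $d$ (\cite[\S1.1]{HL}), and Serre duality gives $H^0(F^D(-t))=H^n(F(t))^*$. By \eqref{eq:top}, the sheaf $F^D(n+2-d)$ has a nonzero section. This section generates a subsheaf $\cO_Y$, where $Y\subset X$ is of pure dimension $n$ without embedded points. By the inequality in \eqref{eq:top}, the image of $W$ in $H^0(\cO_Y(1))$ has dimension at most $n+2$. Hence $Y$ lies in a linear $\PP^{n+1}$. It is therefore a hypersurface there, of some degree $d'\le d$.

Dualizing the inclusion $\cO_Y(d-n-2)\subset F^D$ gives a homomorphism
\[F\longrightarrow F^{DD}\longrightarrow\omega_Y(n+2-d)=\cO_Y(d'-d)\]
which is surjective at the generic points of $Y$. By semistability, $\mu\le\mu(\cO_Y(d'-d))$. So $d'=d$ by \eqref{eq:slope}. The kernel of $F\to\cO_Y$ then has dimension less than $n$, and it vanishes because $F$ is pure. Hence $F\cong I_{Z,Y}$ for a subscheme $Z$ with Hilbert polynomial $Q$.

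(2) By (1), a flat family of pairs $\cZ\subset\cY$ gives a flat family $I_{\cZ,\cY}$ of stable sheaves. We construct an inverse to this operation. Let $\cF$ be a flat family of semistable sheaves on $\PP^{n+1}$ with Hilbert polynomial $P$, over a scheme $T$ of finite type. The divisor $\cY=\Div(\cF)$ of \cite{km} commutes with base change, and $\Div(I_{Z,Y})=Y$. So $\rho\colon\cY\to T$ is a flat family of hypersurfaces of degree $d$. Near a generic point of the support of a fiber, $\cF$ is the cokernel of an injective square matrix whose determinant defines $\cY$. By flatness and purity, such points include all associated points of $\cF$. Hence $\cF$ is an $\cO_\cY$-module.

Each fiber $F$ satisfies $h^n(F(d-n-2))=1$ and, by Theorem \ref{thm:main}, $h^{n-1}(F(d-n-2))=0$. So $R=R^n\rho_*\cF(d-n-2)$ is a line bundle whose formation commutes with base change. Relative duality (\cite{kleiman}) gives an isomorphism
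\begin{equation}\label{eq:duality}
\Hom(\cF(d-n-2),\ \omega_{\cY/T}\otimes\rho^*R')\cong\Hom(R,R')
\end{equation}
for every line bundle $R'$ on $T$, compatible with base change. The sheaf $\omega_{\cY/T}$ equals $\cO_\cY(d-n-2)$ up to a line bundle from $T$. Therefore, after twisting $\cF$ by a line bundle from $T$, the identity of $R$ gives a map $\cF\to\cO_\cY$ which is nonzero on each fiber. On a fiber, $\Hom(I_{Z,Y},\cO_Y)$ is one-dimensional, so the map is a nonzero multiple of the inclusion. Hence $\cF\to\cO_\cY$ is injective with flat cokernel, and $\cF\cong I_{\cZ,\cY}$ for a flat family $\cZ\subset\cY$.

Conversely, suppose that we start from a family $\cZ\subset\cY$. The divisors $\Div(I_{\cZ,\cY})$ and $\cY$ agree outside $\cZ$. They agree everywhere, since $\cZ$ has codimension at least two in each fiber of $\PP^{n+1}\times T\to T$. Under \eqref{eq:duality}, the inclusion $I_{\cZ,\cY}\subset\cO_\cY$ corresponds to an isomorphism of line bundles. So the construction returns $\cZ\subset\cY$. Thus $\bB(d,Q)$ represents the moduli functor of families up to twists from the base, and it is isomorphic to $\bM_{\PP^{n+1}}(P)$.

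Finally, let $Z\subset\PP^{n+1}$ have Hilbert polynomial $Q$. Its ideal sheaf $I_Z$ has type $(1,0;0,e_1,\dots,e_n)$, so it is $e_n$-regular. Hence the spaces $H^0(I_Z(d))$ form a vector bundle on $\Hilb^Q(\PP^{n+1})$, and $\bB(d,Q)$ is its projectivization.
\end{proof}

\begin{rema}
The condition $e_n\le d-3$ cannot be weakened to $e_n\le d-2$. The cokernel $F$ of a general map $\cO_{\PP^3}(-3)^{\oplus2}\to\cO_{\PP^3}(-1)^{\oplus2}$ is a line bundle on a smooth quartic surface, and it has type $(4,0;0,2)$. It satisfies $H^2(F)=0$, whereas $H^2(I_{Z,Y})\ne0$ for every finite subscheme $Z$ of a quartic surface $Y$.
\end{rema}

\begin{coro}\label{cor:linear}
Keep the hypotheses of Theorem \ref{thm:hilb}.
\begin{enumerate}
\item The moduli space $\bM_{\PP^{n+1}}(P)$ is connected.
\item If the scheme $X\subset\PP^N$ is defined by equations of degree less than $d$, then $\bM_X(P)$ is nonempty if and only if $X$ contains a linear $\PP^{n+1}$.
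\end{enumerate}
\end{coro}
\begin{proof}
Part (1) follows from the connectedness of the Hilbert scheme (\cite{har66}). For part (2), a form of degree less than $d$ which vanishes on a hypersurface $Y\subset\PP^{n+1}$ of degree $d$ vanishes on all of $\PP^{n+1}$. So the condition is necessary by Theorem \ref{thm:hilb}. It is sufficient by Example \ref{ex:lex}.
\end{proof}

Choi and Chung ask whether their bounds can be attained on a variety which contains no plane (\cite[\S1]{cc}). Part (2) answers the corresponding question for sheaves of dimension at least two, in the range considered here.

\end{document}
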